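\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\mg}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{\bf Asymptotic Completeness for the $\phi^4_3$ Model\\ with a Space Cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a massive scalar field in $2+1$ dimensions whose quartic
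self-interaction is confined to a bounded region of space. The
ultraviolet cutoff is removed, with the usual counterterms. For every
continuum limit of the lattice approximations we prove that the wave
operators exist and are unitary. There is no restriction on the coupling
or on the energy. The proof combines a trace estimate, derived from
correlation inequalities, with propagation estimates for the field
outside the interaction region. It does not require the renormalized
Hamiltonian to act on Fock space.
\end{abstract}

\tableofcontents

\section{Introduction}

A quantum field that interacts only in a bounded region should behave, at
large times, like a bound state accompanied by finitely many free
particles. The assertion that all states behave in this way is
\emph{asymptotic completeness} (AC). For polynomial self-interactions in
one space dimension it is a theorem of Derezi\'nski and G\'erard
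\cite{DG2}. There, Wick ordering removes all ultraviolet divergences, and
the Hamiltonian is a sum $H_0+V$ of operators on Fock space.

In two space dimensions this structure is lost. The quartic interaction
needs infinite renormalizations of the mass, the vacuum energy and the
wave function, and Glimm \cite{Gl} found that the renormalized
Hamiltonian leaves Fock space even in the presence of a space cutoff. One
therefore has neither a bare number operator nor an interaction operator
to work with. In this paper we prove AC for this model, the space-cutoff
$\phi^4_3$ theory, at all couplings and energies.

We define the model through its lattice approximations. Fix a mass $m>0$,
a number $r_0\in\R$ and a Lipschitz function $g\ge0$ on $\R^2$ with
compact support $\Lambda$. Let $\LL=\eps\Z^2/L\Z^2$, identified with a
subset of $[-L/2,L/2)^2$, and write $\int dx=\eps^2\sum_{x\in\LL}$. Let
$\phi(x),\pi(x)$ be canonical variables on $L^2(\R^{\LL})$, and let
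$\omega_\eps=(m^2-\Delta_\eps)^{1/2}$. We set
\begin{gather*}
H_0=\tfrac12\int(\pi^2+\phi\,\omega_\eps^2\phi)\,dx-\text{const},\qquad
V=\int\big(\tfrac14g\phi^4+\tfrac12\mu_\eps\phi^2\big)dx,\\
H_{\eps,L}=H_0+V-\inf\sigma(H_0+V),\qquad
\mu_\eps=g\,(-3c_\eps+6d_\eps g+r_0),
\end{gather*}
where $\inf\sigma(H_0)=0$. The counterterms are those of perturbation
theory: if $C^\eps$ is the Green function of $-\partial_t^2+\omega_\eps^2$
on $\R\times\eps\Z^2$, then $c_\eps=C^\eps(0)=O(\eps^{-1})$ and
$d_\eps=\int(C^\eps)^3=O(|\log\eps|)$.

By a \emph{continuum limit} we mean a limit in $\cS'$, along a sequence
$\eps\to0$, $L\to\infty$, of all the Wightman distributions in the ground
state of $H_{\eps,L}$. Reconstruction gives a Hilbert space $\cH$, a
field $\phi(t,x)$, a Hamiltonian $H\ge0$ and a cyclic vector $\Omega$
with $H\Omega=0$. Let $1_E$ be the spectral projection of $H$ for
$[0,E]$, let $\cD=\bigcup_E\Ran1_E$, and let $\cH_{\rm pp}$ be the closed
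span of the eigenvectors of $H$.

Let $\omega=(m^2-\Delta)^{1/2}$, let $\cF$ be the bosonic Fock space over
$L^2(\R^2)$, and put $\cS_0=\{h:\hat h\in C_0^\infty(\R^2\setminus0)\}$.
For $h\in\cS_0$ we write $h_s=e^{-is\omega}h$. With any real
$\varrho\in C_0^\infty(\R)$ of integral one, the asymptotic creation
operators are the LSZ limits
\begin{equation}\label{LSZ}
a_\pm^*(h)=\lim_{t\to\pm\infty}\frac1{\sqrt2}\int\varrho(s-t)
\Big[(\omega^{1/2}h_s)(x)\,\phi(s,x)
-i(\omega^{-1/2}h_s)(x)\,\partial_s\phi(s,x)\Big]ds\,dx .
\end{equation}

\begin{theorem}[Asymptotic completeness]\label{main}
Let $m$, $g$ and $r_0$ be as above. Every sequence $\eps\to0$,
$L\to\infty$ has a subsequence along which a continuum limit exists. In
every continuum limit the following holds.
\begin{enumerate}
\item[i)] The limits \eqref{LSZ} exist in norm on each $\Ran1_E$ and
leave $\cD$ invariant.
\item[ii)] The wave operators $W_\pm:\cH_{\rm pp}\otimes\cF\to\cH$,
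defined for eigenvectors $\psi$ by
\[
W_\pm\big(\psi\otimes\sqrt{n!}\;h_1\otimes_s\dots\otimes_s h_n\big)
=a_\pm^*(h_1)\cdots a_\pm^*(h_n)\psi,
\]
are unitary, and
$W_\pm^*HW_\pm=H|_{\cH_{\rm pp}}\otimes1+1\otimes{\rm d}\Gamma(\omega)$.
\end{enumerate}
In particular, the scattering operator $W_+^*W_-$ is unitary, $H$ has no
singular continuous spectrum, and $\sigma_{\rm ac}(H)=[m,\infty)$.
\end{theorem}

We do not prove that different subsequences have the same limit, nor do
we compare the lattice with other regularizations. The theorem applies to
each limit.

Semiboundedness of the $\phi^4_3$ Hamiltonian was proved by Glimm and
Jaffe \cite{GJ1}, and the Euclidean model in finite volume was
constructed by Feldman \cite{Fe}. A short construction at weak coupling
is due to Brydges, Fr\"ohlich and Sokal \cite{BFS3}. On a spatial torus,
where there is no scattering, Barashkov and Gunaratnam \cite{BG} showed
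that the Hamiltonian has discrete spectrum and a simple ground state.

Asymptotic fields for space-cutoff $P(\phi)_2$ models go back to
H{\o}egh-Krohn \cite{HK}. Besides \cite{DG2}, AC is known for massive
Pauli--Fierz Hamiltonians \cite{DG1} and for the confined, renormalized
massive Nelson model \cite{Am}. G\'erard and Panati \cite{GP} extended
\cite{DG2} to a general class of Wick polynomials with square integrable
kernels that obey higher order number estimates. In two space dimensions
their theorem requires an ultraviolet cutoff. All these proofs take place
in Fock space.

The paper is organized as follows.

In \emph{Sect.}~\ref{s:eucl} we collect the correlation inequalities that
we need. In \emph{Sect.}~\ref{s:bounds} we bound the field by the
Hamiltonian, uniformly in the cutoffs. After a large mass is added, the
method of \cite{BFS3} controls the two-point function at any coupling; it
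is used in this way in \cite{BD}. We remove the added mass by a maximum
principle for the magnetization in a strong external field.

\emph{Sect.}~\ref{s:trace} contains the main ultraviolet estimate. If
$Q_R$ projects onto the states with no free particle outside a disc of
radius $R$, then $\Tr(Q_Re^{-H_{\eps,L}})$ is bounded uniformly in $\eps$
and $L$. To prove this, we switch off the interaction with one mass term
and cut open the time circle with another. The logarithm of the trace is
then controlled by an integral of the squared two-point function between
two separated regions.

In \emph{Sect.}~\ref{s:wave} we build annihilation operators $b_x$ from
the field outside $\Lambda$, and we construct $W_\pm$. The operators
$b_x^*b_x$ are detectors in the sense of Araki and Haag \cite{AH}, and
they obey a bound of the type found by Buchholz \cite{Bu}. In
\emph{Sect.}~\ref{s:comp} we show that, at bounded energy, distant
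detectors control the norm of a state up to a compact operator. This is a
phase space property in the spirit of Haag and Swieca \cite{HS}.

In \emph{Sect.}~\ref{s:prop} we apply Enss' decomposition into incoming
and outgoing waves \cite{En} to the function $x\mapsto b_xe^{-itH}\psi$.
If $\psi$ contains no asymptotic particle, all its distant particles are
almost at rest. In \emph{Sect.}~\ref{s:AC} we deduce that such a $\psi$
is a bound state. The reduction of AC to this statement follows
\cite{DG1,DG2}; induction in energy steps fixed by the boson mass is also
used in \cite{FGS}. \emph{Sect.}~\ref{s:out} is an outlook, and two
appendices contain auxiliary estimates.

\section{Euclidean Measures and Correlation Inequalities}\label{s:eucl}

Throughout, $\eps$ is small and $L$ is large. Constants $K<\infty$ and
$c>0$ may depend on $m,g,r_0$ but not on $\eps,L$. When working on the
lattice we write $H$ and $\omega$ for $H_{\eps,L}$ and $\omega_\eps$. We
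fix a smooth function $0\le\chi\le1$ which vanishes near $\Lambda$ and
equals one outside a bounded set, and a disc $\Lambda'$ containing the
unit neighborhood of $\operatorname{supp}(1-\chi)$.

Euclidean points are $z=(t,x)\in(\R/\beta\Z)\times\LL$, with $\beta\ge1$.
The distance from $z$ to $0$ is $|z|$, and $|z|_\eps=|z|+\eps$. Let
$\cL=-\partial_t^2+\omega^2$ and $C=\cL^{-1}$, and let $C_\kappa$ be the
same covariance with mass $\kappa$. For bounded functions $U,\eta\ge0$ we
consider the probability measure proportional to
\[
\exp\Big(-\int_0^\beta V\,dt-\frac12\int U\phi^2dz+\int\eta\phi\,dz\Big)
\,d\mu_C(\phi),
\]
where $\mu_C$ is Gaussian. Semicolons denote truncated expectations, and
$\mg(z)=\av{\phi_z}$ is the magnetization. We write $S=S_U$ for the
two-point function and $u_4$ for the truncated four-point function, both
\emph{at $\eta=0$}. Kernels are identified with integral operators.

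At fixed $\eps$ and $L$, these measures are limits of finite ferromagnets
obtained by discretizing time. Hence the following inequalities hold; see
\cite[Ch.~4]{GJ2} and \cite{EMN}.
\begin{quote}
{\bf Griffiths.} All moments are nonnegative. They increase with $\eta$,
and they decrease when $U$ or the coefficient of $\phi^4$ is increased.

{\bf Lebowitz.} $u_4\le0$. Thus, at $\eta=0$,
$\av{\phi_z\phi_{z'};\phi_w^2}\le2S(z,w)S(w,z')$.

{\bf GHS.} $\av{\phi_z;\phi_{z'};\phi_w}\le0$. Consequently
$0\le\av{\phi_z;\phi_w}\le S(z,w)$, $\mg\le S\eta$, and
$\av{\phi_z;\phi_w^2}\le2\mg(w)\av{\phi_z;\phi_w}$. At $\eta=0$,
$\av{e^{\pm\phi(f)}}\le e^{\av{\phi(f)^2}/2}$ for $f\ge0$.
\end{quote}

\begin{lemma}\label{skel}
i) With a numerical constant $K$, and a sum over the three pairings,
\begin{multline*}
\Big|u_4(z_1,\dots,z_4)+6\int g(v)\prod_iS(z_i,v)\,dv\Big|\\
\le K\sum_{ij|kl}\iint g(v)g(w)S(z_i,v)S(z_j,v)S(v,w)^2S(w,z_k)S(w,z_l)
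\,dv\,dw .
\end{multline*}
ii) Let $\bar\mg=\sup\mg$, $\bar u=\sup S\eta$ and
$I_p(z)=\int g(v)S(z,v)^p\,dv$. Then
\[
\av{\phi_z;\phi_z}\ge S(z,z)-4\bar u^2I_2(z),\qquad
\av{\phi_z;\phi_z;\phi_z}\ge-\bar\mg\,\big(6I_3(z)+4\bar u^2I_2(z)\big).
\]
\end{lemma}

Part i) is a form of the skeleton inequalities of \cite{BFS2}. Since $g$
is not constant, we prove both parts in Appendix~\ref{a:rw}.

\section{Bounds on the Field and the Continuum Limit}\label{s:bounds}

\subsection{Large Mass}

\begin{lemma}\label{large}
There are $M_0\ge1$ and $\gamma>0$ such that, for $\beta\ge1$, constant
$M\in[M_0,\eps^{-2}]$ and $\kappa^2=m^2+M$,
\[
|S_M(z,z')-C_\kappa(z-z')|\le\kappa\,e^{-\gamma\kappa|z-z'|}.
\]
\end{lemma}

\begin{proof}
We follow \cite{BFS3}. Rescale lengths and the field so that $\kappa=1$.
In this proof $C$, $S$ and $\eps\le2$ refer to the new units, and
$\gamma$ is taken from \eqref{B1}. The coupling becomes
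$\lambda=g/\kappa$. Its supremum and its Lipschitz constant are at most
$\bar\lambda=K/\kappa$. By \eqref{B2}, the counterterm becomes
$\lambda(-3C(0)+6\lambda d+\rho)$, where $d=\int C^3$ and $|\rho|\le K$.

Put $D=S-C$ and $\|D\|=\sup e^{\gamma|z-z'|}|D(z,z')|$, and suppose that
$\|D\|\le1$. Then $S\le K(1+r^{-1})e^{-\gamma r}$, where
$r=|z-z'|_\eps$. Integration by parts and Lemma~\ref{skel}~i) give
\begin{equation}\label{SD}
D=C\Big[-\lambda(3D_{\rm diag}+\rho)+6\lambda(S^3-C^3)\lambda
+6(\lambda C^3\lambda-d\lambda^2)\Big]S+\mathcal R,\qquad
|\mathcal R|\le K\bar\lambda^3\,CNS .
\end{equation}
Here powers of kernels are pointwise, $D_{\rm diag}(z)=D(z,z)$, and
\[
N(z,z')=S(z,z')\int S(z,v)^2S(v,z')^2dv .
\]
Both $N$ and $|S^3-C^3|$ are at most $K(1+r^{-2})e^{-5\gamma r/2}$.

The kernel of $C(\lambda C^3\lambda-d\lambda^2)$ is
\[
\lambda(z')\int\big[C(z-w)\lambda(w)-C(z-z')\lambda(z')\big]C(w-z')^3dw .
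\]
By \eqref{B1}, the region $|w-z'|\le r/4$ contributes at most
$K\bar\lambda^2r^{-1}e^{-2\gamma r}$. On the complement we estimate the
two terms separately and get
$K\bar\lambda^2r^{-1}(1+|\log r|)e^{-2\gamma r}$.

Thus each kernel to the left of the last factor $S$ in \eqref{SD} is
bounded by $K\bar\lambda(1+r^{-3/2})e^{-2\gamma r}$. Composing with $S$,
we obtain $\|D\|\le K\bar\lambda\le1/2$ if $M_0$ is large. The same
implication holds with $\theta\lambda$ in place of $\lambda$, for
$0\le\theta\le1$ and with $\rho$ fixed. The norm $\|D\|$ is continuous in
$\theta$ and vanishes at $\theta=0$, so it never exceeds $1/2$.
\end{proof}

Together with \eqref{B1}, \eqref{B2} and the Lipschitz continuity of $g$,
the lemma yields, for $S=S_M$ and with $K$ independent of $M$ and $\beta$,
\begin{equation}\label{cons}
\int S(z,v)dv\le\frac K{\kappa^2},\quad
\int S(z,v)^2dv\le\frac K\kappa,\quad
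|S(z,z)-c_\eps|+|I_3(z)-d_\eps g(z)|\le K\kappa .
\end{equation}
For $M>\eps^{-2}$ we use instead that $\mu_\eps\ge-K/\eps$. Dropping the
quartic term, Griffiths' inequality bounds $S_M$ by the free covariance
with squared mass $M/2$. Hence
\begin{equation}\label{huge}
\int S_M(z,z')\,e^{c(\sqrt M|t-t'|+|x-x'|/\eps)}dz'\le K/M
\qquad(M>\eps^{-2}).
\end{equation}

\subsection{Removal of the Added Mass}

\begin{prop}\label{mag}
There is $u>0$, independent of $\eps,L$ and $\beta\ge1$, such that
$\mg\le u$ for $U=0$ and $0\le\eta\le m^2u$.
\end{prop}

\begin{proof}
First take $U=M$ as in Lemma~\ref{large}, and $\eta=\kappa^2u$. Then
$\mg$ is independent of $t$, and $\bar u\le Ku$ by \eqref{cons}.
Integration by parts gives
\[
(-\Delta_\eps+\kappa^2)\mg
+g\big(\mg^3+3\mg\av{\phi;\phi}+\av{\phi;\phi;\phi}\big)+\mu_\eps\mg
=\kappa^2u .
\]
At a maximum of $\mg$ we have $-\Delta_\eps\mg\ge0$. At this point,
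Lemma~\ref{skel}~ii) and \eqref{cons} show that the divergent terms
cancel, and that
\[
\kappa^2u\ge\kappa^2\bar\mg
+g\,\bar\mg\,\big(\bar\mg^2-K\kappa-Ku^2/\kappa\big).
\]
Fix $M$ with $\kappa\ge2K$, and then $u$ with $u^2\ge2K\kappa$. If
$\bar\mg>u$, the last bracket is positive, which is a contradiction. So
$\bar\mg\le u$.

Now let $\mg_\theta$ be the magnetization for $U=\theta\in[0,M]$ and
$\eta=(m^2+\theta)u$. By GHS,
\[
-\partial_\theta\mg_\theta(z)
=\int\big(\tfrac12\av{\phi_z;\phi_w^2}-u\av{\phi_z;\phi_w}\big)dw
\le\int\av{\phi_z;\phi_w}\,(\mg_\theta(w)-u)\,dw .
\]
The kernel on the right is nonnegative, and it is bounded at fixed
$\eps,L,\beta$. Since $\sup(\mg_\theta-u)_+$ vanishes at $\theta=M$,
Gronwall's lemma shows that it vanishes at $\theta=0$. Smaller fields
$\eta$ are covered by Griffiths' inequality.
\end{proof}

Integrating the magnetization, we obtain for $U=\eta=0$
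\begin{equation}\label{expb}
\av{e^{\phi(f)}}\le\av{e^{\phi(|f|)}}\le e^{u\|f\|_1}
\qquad\text{if }\|f\|_\infty\le m^2u .
\end{equation}

\begin{corollary}\label{two}
For $\beta=1$ and all $M\ge0$,
\[
\sup_z\int S_M(z,v)\,dv\le\frac K{1+M},\qquad
S_0(z,z')\le K\big(1+|z-z'|_\eps^{-1}\big).
\]
In particular $\sup_z\int S_0(z,v)^{5/2}dv\le K$.
\end{corollary}

\begin{proof}
Let $f(t,x)=m^2u1_{\Lambda'}(x)$. By Griffiths' inequality,
Proposition~\ref{mag} and \eqref{expb},
$(S_0f)(z)\le\av{\phi_ze^{\phi(f)}}\le K$. Since $\chi$ vanishes on
$\Lambda$, integration by parts gives $S_0\cL\chi=\chi$. Therefore
\[
m^2S_01=\chi+S_0\big(m^2(1-\chi)+\Delta_\eps\chi\big)\le K .
\]
With \eqref{cons}, \eqref{huge} and $S_M\le S_0$, this proves the first
bound. By Lebowitz' inequality,
\[
-\partial_MS_M(z,z')\le\int S_M(z,v)S_M(v,z')\,dv .
\]
The Schur test and Gronwall's lemma give
$\|S_0(z,\cdot)\|_2\le e^{KM_0}\|S_{M_0}(z,\cdot)\|_2\le K$. The same
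differential inequality then gives $S_0\le S_{M_0}+K$.
\end{proof}

\subsection{The Continuum Limit}\label{s:limit}

\begin{corollary}\label{fb}
For functions $f$ on $\LL$ put $|f|_*=\|f\|_1+\|f\|_\infty$. Then
$\|\phi(f)(H+1)^{-1}\|\le K|f|_*$. If $f$ vanishes on $\Lambda$, then
also $\|\pi(f)(H+1)^{-1}\|\le K(|f|_*+|\Delta_\eps f|_*)$.
\end{corollary}

\begin{proof}
Let $f$ be real. For a time-independent $f$, the left side of
\eqref{expb} equals $\Tr e^{-\beta(H-\phi(f))}/\Tr e^{-\beta H}$. Letting
$\beta\to\infty$ and rescaling $f$, we get $\pm\phi(f)\le K|f|_*(H+1)$.
Conjugating $H\ge0$ with $e^{\pm i\phi(f)}$ gives
$\pm\pi(f)\le H+\|f\|_2^2/2$, and thus the same form bound for $\pi(f)$.
We have $i[H,\phi(f)]=\pi(f)$, and $i[H,\pi(f)]=-\phi(\omega^2f)$ if $f$
vanishes on $\Lambda$. Now apply the commutator theorem
\cite[Sect.~X.5]{RS}: if $\pm A$ and $\pm i[H,A]$ are bounded by $H+1$ as
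forms, then $\|A(H+1)^{-1}\|$ is at most a numerical constant.
\end{proof}

Schwartz functions are transferred to $\LL$ by periodization and
restriction. For $F\in\cS(\R^3)$ let
$\phi(F)=\int\alpha_t(\phi(F(t,\cdot)))\,dt$, where
$\alpha_t(X)=e^{itH}Xe^{-itH}$. Since $[H,\phi(F)]=i\phi(\partial_tF)$,
Corollary~\ref{fb} bounds $\|(H+1)^j\phi(F)(H+1)^{-j-1}\|$ by a Schwartz
seminorm of $F$, for each $j$ and uniformly in $\eps,L$. The Wightman
distributions are therefore equicontinuous, and continuum limits exist
along subsequences. We fix one of them.

Every polynomial vector $\int F(z_1,\dots,z_n)\phi(z_1)\cdots\phi(z_n)
\Omega$ in $\cH$, with $F$ a Schwartz function, has a counterpart on each
lattice. Inner products of counterparts converge, and the correspondence
respects $H$ and $f(H)$, $f\in\cS(\R)$. We denote by $\mathcal P_E$ the
span of the vectors
\begin{equation}\label{PE}
f(H)\phi(F_1)\cdots\phi(F_n)\Omega,\qquad f\in C_0^\infty((-\infty,E+1)),
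\end{equation}
where the Fourier transforms of the $F_i$ in $t$ have compact support.
The closure of $\mathcal P_E$ contains $\Ran1_E$, and the counterparts of
its elements have energy at most $E+1$.

\section{A Trace Estimate}\label{s:trace}

In this section we work on the lattice, with $\beta=1$. We first show
that a large mass suppresses correlations even if it is present in a
subregion only.

\begin{lemma}\label{screen}
Let $M\ge M_0$, $X\subset X'$, and $U\ge M$ on $X'$. Suppose that $X$ and
the complement $O$ of $X'$ are at distance at least $\delta$. If
$M>\eps^{-8}$, suppose that this holds for the time coordinates alone.
Then, for $p=1,\infty$,
\[
\|1_OS_U1_X\|_{L^p}\le KM^Ke^{-cM^{1/8}\delta}\,\|1_X\|_{L^p}.
\]
\end{lemma}

\begin{proof}
Let $S^\theta$ belong to the potential $M1_{X'}+\theta1_O$,
$0\le\theta\le M$, and consider the function $v_\theta=1_OS^\theta1_X$.
By Lebowitz' inequality, $-\partial_\theta v_\theta\le S^\theta v_\theta$.
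The potential is at least $\theta$ everywhere, so $S^\theta$ has norm at
most $K/(1+\theta)$ on $L^p$, by Corollary~\ref{two}. Hence
$\|v_0\|_p\le(1+M)^K\|v_M\|_p$. Lemma~\ref{large} and \eqref{huge} bound
$v_M$, and $S_U\le S^0$ by Griffiths' inequality.
\end{proof}

\begin{prop}\label{ratio}
$\Tr e^{-H}\le K\Tr e^{-H_0}$.
\end{prop}

\begin{proof}
Let $\rho(s)=(1+s)^{-1/16}/8$, and define
\begin{gather*}
A_s=\{x:\operatorname{dist}(x,\Lambda)\le\rho(s)\},\qquad
A'_r=\{(t,x):|t|\le\rho(r)\},\\
U_{s,r}(t,x)=\int_0^s1_{A_\tau}(x)\,d\tau+\int_0^r1_{A'_\tau}(t,x)\,d\tau .
\end{gather*}
Add $\frac12\int U_{s,0}\phi^2dx$ to $H$ and to $H_0$, and subtract the
ground state energies. Call the results $H^s$ and $H_0^s$, and put
$Z(s)=\Tr e^{-H^s}/\Tr e^{-H_0^s}$. We must bound $Z(0)$.

\emph{Step 1: $Z(s_1)\le K$ for $s_1=\eps^{-8}$.}
By the Feynman--Kac formula,
\begin{equation}\label{FK}
Z(s)=e^{\mathcal E(s)}\,\mathbb E_s\,e^{-\int Vdt},\qquad
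\mathcal E(s)=\inf\sigma(H_0^s+V),
\end{equation}
where $\mathbb E_s$ is Gaussian with covariance $(\cL+U_{s,0})^{-1}$. On
$\Lambda$ we have $U_{s,0}=s$. Dropping $-\Delta_\eps$, we see that for
$s=s_1$ the variance of $\phi$ on $\Lambda$ is at most
$K\eps^{-2}s_1^{-1/2}=K\eps^2$. This holds under $\mathbb E_{s_1}$ and in
the ground state of $H_0^{s_1}$. Since $|\mu_\eps|\le K/\eps$, the
variational principle gives $\mathcal E(s_1)\le K$. Jensen's inequality
bounds the expectation in \eqref{FK} by
$\sup_{x\in\Lambda}\mathbb E_{s_1}e^{K\phi(0,x)^2/\eps}\le K$.

\emph{Step 2: interpolation.}
Let $\delta_s(x)$ be the thermal expectation of $\phi(x)^2$ for $H^s$
minus its ground state expectation. Then
$-\partial_s\log\Tr e^{-H^s}=\frac12\int_{A_s}\delta_s\,dx$. The
corresponding difference for the harmonic Hamiltonian $H_0^s$ is
nonnegative. Hence $-\partial_s\log Z(s)\le\frac12\int_{A_s}\delta_s\,dx$.

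Now fix $\eps,L,s$ and let $r\to\infty$. The forms $\cL+U_{s,r}$ increase
to a form whose potential is not integrable at $t=0$, so that its domain
consists of functions vanishing there. The covariances, and with them the
interacting expectations, converge to those on the time interval $(0,1)$
with Dirichlet conditions and a potential $\ge U_{s,0}$. By Griffiths'
inequality, $\av{\phi_z^2}$ increases if we lower this potential to
$U_{s,0}$ and enlarge the interval to $\R$. This last expectation is the
one in the ground state of $H^s$. By Lebowitz' inequality, for every
$z=(t,x)$ with $t\in I=[1/4,3/4]$,
\[
\delta_s(x)\le-\int_0^\infty\partial_r\av{\phi_z^2}_{U_{s,r}}dr
\le\int_0^\infty dr\int_{A'_r}S_{U_{s,r}}(z,z')^2dz' .
\]
Averaging over $t\in I$, we arrive at
\begin{equation}\label{dbl}
\log Z(0)\le K+\int_0^{s_1}ds\int_0^\infty dr
\int_{I\times A_s}dz\int_{A'_r}dz'\;S_{U_{s,r}}(z,z')^2 .
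\end{equation}

\emph{Step 3: the integral is bounded.}
We claim that
\begin{equation}\label{L1}
\int_{I\times A_s}\int_{A'_r}S_{U_{s,r}}\le Ke^{-c(r+s)^{1/16}}
\qquad(s\le s_1).
\end{equation}
Let $M=\max(r,s)/2$. For $M<M_0$ use Corollary~\ref{two}. Otherwise apply
Lemma~\ref{screen} with $\delta=cM^{-1/16}$, as follows. If $r\ge s$,
take $X=A'_r$, $X'=A'_{r/2}$ and $p=\infty$. If $s>r$, so that
$M\le\eps^{-8}$, take $X=I\times A_s$, $X'=(1/8,7/8)\times A_{s/2}$ and
$p=1$. In both cases the other region of integration lies outside $X'$,
and only the bounded volume of $I\times A_s$ enters. This proves
\eqref{L1}.

Finally $\iint S^2\le(\iint S)^{1/3}(\iint S^{5/2})^{2/3}$, and the last
factor is bounded by Corollary~\ref{two}. So \eqref{dbl} is bounded.
\end{proof}

We identify $L^2(\R^\LL)$ with the Fock space over $\ell^2(\LL)$. Then
$H_0={\rm d}\Gamma(\omega)$, and $\phi(x)$ is the sum of the creation and
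annihilation operators of $v_x=(2\omega)^{-1/2}\delta_x$. Let $P$ be the
orthogonal projection onto the span of $\{v_x:|x|\le R\}$, and put
$\bar P=1-P$ and $Q_R=\Gamma(P)$. In the ground state representation of
$H_0$, the projection $Q_R$ is the conditional expectation given the
field in $\{|x|\le R\}$.

\begin{theorem}[Trace estimate]\label{trace}
For each sufficiently large $R$ there is $K_R$ such that
$\Tr(Q_Re^{-H})\le K_R$ for all small $\eps$ and all $L\ge8R$.
\end{theorem}

\begin{proof}
The operator $Q_R$ is given by a Gaussian Markov kernel. Hence
\begin{equation}\label{FKQ}
\Tr(Q_Re^{-H})=\Tr(Q_Re^{-H_0})\;e^{\mathcal E(0)}\;
\mathbb E_Q\,e^{-\int_0^1Vdt},
\end{equation}
where $\mathbb E_Q$ is a centered Gaussian expectation on paths.

The first factor is $\det(1-Pe^{-\omega}P)^{-1}
\le\exp(K\|e^{-\omega/2}P\|_{\rm HS}^2)$. Let $j_R$ be a smooth cutoff
which equals one for $|x|\le R$ and zero for $|x|\ge2R$. Then
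$P=\omega^{-1/2}j_R\omega^{1/2}P$, so that
$\|e^{-\omega/2}P\|_{\rm HS}\le m^{-1}\|\omega j_Re^{-\omega/2}\|_{\rm HS}
\le KR$. In the last step we used
$\|\omega f\|^2=\|\nabla_\eps f\|^2+m^2\|f\|^2$.

By \eqref{FK} and Proposition~\ref{ratio}, it remains to show that
\begin{equation}\label{cmp}
\mathbb E_Q\,e^{-\int Vdt}\le K\,\mathbb E_0\,e^{-\int Vdt}.
\end{equation}
By Wick's theorem, the covariance of $\mathbb E_Q$ for $s,t\in[0,1]$ is
\[
C_Q(t,x;s,y)=\av{v_x,e^{-|t-s|\omega}v_y}
+\av{e^{-t\omega}v_x,G_Pe^{-(1-s)\omega}v_y}
+\av{e^{-s\omega}v_y,G_Pe^{-(1-t)\omega}v_x}.
\]
Here $G_P=\sum_{n\ge0}P(e^{-\omega}P)^n$ is the inverse of
$P(1-e^{-\omega})P$ on $\Ran P$. The covariance $C$ is given by the same
formula with $G=(1-e^{-\omega})^{-1}$. The Schur complement formula says
that $G-G_P=G\bar PN\bar PG$, where $N$ is the inverse of $\bar PG\bar P$
on $\Ran\bar P$, and $\|N\|\le1$. With $w(t,x)=\bar PGe^{-t\omega}v_x$ we
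therefore have
\begin{equation}\label{diff}
(C-C_Q)(t,x;s,y)=\av{w(t,x),Nw(1-s,y)}+\av{w(s,y),Nw(1-t,x)} .
\end{equation}

Let $x\in\Lambda'$. Then $w(0,x)-w(1,x)=\bar Pv_x=0$, so $w$ is
continuous on the time circle, and $\cL w=\delta(t)\bar P\omega v_x$.
Moreover $\|\bar P\omega^{-1/2}f\|\le m^{-1/2}\|1_{|x|>R}f\|$ for all
$f$. By \eqref{B3}, the vectors $w$, $\nabla_\eps w$ and
$\bar P\omega v_x$ thus have norm at most $K/R$. Define the measure
\[
d\sigma=(dt+\delta_0(dt))\,1_{\Lambda'}(x)\,dx .
\]
We have shown that $\cL((1-\chi)w)$ has a density of norm at most $K/R$
with respect to $\sigma$. For $x\in\Lambda$ we have
$w=C\cL((1-\chi)w)$. The same statements hold for $w(1-t,x)$. Hence
\eqref{diff} implies that, over $\Lambda$,
\[
C_Q=C+C\cK C,\qquad |\cK|\le K/R^2,
\]
where $\cK$ is a symmetric kernel with respect to $\sigma\otimes\sigma$.

Let $\hat C$ be the operator on $L^2(\sigma)$ with kernel $C$. Both the
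mass of $\sigma$ and $\sup_z\int C(z-v)\,d\sigma(v)$ are bounded. For
large $R$, the kernel of $\cK'=\cK(1+\hat C\cK)^{-1}$ is therefore bounded
by $\delta=K/R^2$. The Gaussian measure with covariance $C+C\cK C$ has a
density proportional to $\exp\frac12\av{\phi,\cK'\phi}_{L^2(\sigma)}$
with respect to $\mu_C$. Its normalizing constant is at least $1/K$, by
Jensen's inequality. Since $V$ depends only on the field in $\Lambda$,
\[
\frac{\mathbb E_Q\,e^{-\int Vdt}}{\mathbb E_0\,e^{-\int Vdt}}
\le K\av{e^{\frac12\av{\phi,\cK'\phi}}}
\le K\av{e^{\frac\delta2(\int\phi\,d\sigma)^2}}
\le K\Big(1-\delta\iint S_0\,d\sigma\,d\sigma\Big)^{-1/2}.
\]
The second inequality follows by expanding the exponential and using
Griffiths' inequality. The third follows from the GHS bound on
exponential moments, by a Gaussian integration. By Corollary~\ref{two},
$\iint S_0\,d\sigma\,d\sigma\le K$. This proves \eqref{cmp} for large $R$.
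\end{proof}

\section{Annihilation Operators and Existence of the Wave Operators}
\label{s:wave}

From now on, wave functions $h$ are Schwartz functions (or functions on
$\LL$) with momentum support in a fixed ball. Constants may depend on
this ball, on an energy $E$, and on an arbitrary integer $j$. Let
$\av x=(1+x^2)^{1/2}$ and $|h|_j=\|\av x^{-j}h\|_2$. On the lattice we
define
\[
a^*(h)=\frac1{\sqrt2}\big[\phi(\chi\omega^{1/2}h)
-i\pi(\chi\omega^{-1/2}h)\big].
\]
Its adjoint is $a(h)$, and $a^\#$ stands for either operator. These
operators involve only the field outside $\Lambda$.

\begin{lemma}\label{aa}
The operators $a^\#(h)$ have continuum limits, defined on $\cD$. The
following bounds hold in the limit, and uniformly on the lattice.
\begin{enumerate}
\item[i)] $\|a^\#(h)1_E\|\le K\|h\|_1$.
\item[ii)] As forms on $\cD$, $[a(h),a^*(h')]-\av{h,h'}$ and
$[a(h),a(h')]$ are numbers of modulus at most $K|h|_j|h'|_j$.
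\item[iii)] $\|([H,a(h)]+a(\omega h))1_E\|
+\|([H,a^*(h)]-a^*(\omega h))1_E\|\le K|h|_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the lattice, i) follows from Corollary~\ref{fb}. The numbers in ii)
are integrals containing the factor $1-\chi^2$. For iii), put
$Y^\chi=\omega(\chi\phi)+i\chi\pi$, so that
$a(h)=\int\bar h\,(2\omega)^{-1/2}Y^\chi dx$. Since $\chi$ vanishes on
$\Lambda$,
\begin{equation}\label{eom}
[H,Y^\chi]=-\omega Y^\chi+[\omega^2,\chi]\phi .
\end{equation}
The last term is supported in $\Lambda'$, and Corollary~\ref{fb} applies
to it. On $\Lambda'$, any smooth Fourier multiplier applied to $h$ gives
a function bounded by $K|h|_j$. This proves ii) and iii).

By i) and iii), $t\mapsto\alpha_t(a^\#(h))1_E$ is Lipschitz in norm,
uniformly in $\eps$ and $L$. So $a^\#(h)1_E$ is uniformly approximated by
its smooth time averages. As $\pi=\partial_t\phi$, these are of the form
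$\phi(F_\eps)1_E$, with $F_\eps$ convergent in $\cS(\R^3)$. This defines
$a^\#(h)$ on $\mathcal P_E$, in such a way that all inner products
converge. The three bounds pass to the limit and extend to $\Ran1_E$ by
continuity.
\end{proof}

Integrating iii), we obtain, with a power $N$ depending on $j$,
\begin{equation}\label{SR}
\|(\alpha_t(a^\#(h))-a^\#(e^{it\omega}h))1_E\|\le K\av t^N|h|_j .
\end{equation}
Choose $\zeta\in\cS(\R)$ such that
$\hat\zeta(\lambda)=\int\zeta(t)e^{-it\lambda}dt$ is real, belongs to
$C_0^\infty((m/2,\infty))$, and equals one on the values of $\omega$ in
the momentum ball. Put
\[
b(h)=\int\zeta(t)\,\alpha_t(a(h))\,dt .
\]
Then $b(h)$ lowers the energy by at least $m/2$, and $b^*(h)$ raises it
by a bounded amount. By \eqref{SR},
\begin{equation}\label{ab}
\|(b^\#(h)-a^\#(h))1_E\|\le K|h|_j .
\end{equation}
Let $0\le\vartheta\le1$ be a smooth, even Fourier multiplier supported in
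the momentum ball. We write $\vartheta_x=\vartheta\delta_x$,
$a_x=a(\vartheta_x)$ and $b_x=b(\vartheta_x)$. Then
\begin{equation}\label{comm}
\|[b_x,b_y]1_E\|+\|([b_x,b_y^*]-\av{\vartheta_x,\vartheta_y})1_E\|
\le K(\av x+\av y)^{-j}.
\end{equation}
Indeed, the energy transfers are bounded, so it suffices to estimate
forms between vectors of bounded energy. Suppose that $|x|\ge|y|$. In
$[\alpha_t(a_x),\alpha_s(a_y^\#)]$, replace $\alpha_t(a_x)$ by
$\alpha_s(a(e^{i(t-s)\omega}\vartheta_x))$. By \eqref{SR} the error is at
most $K\av{t-s}^N\av x^{-j}$. Now use Lemma~\ref{aa}~ii) and integrate
over $t$ and $s$.

For the rest of this section we work in the continuum.

\begin{lemma}\label{AA}
The map $(A\psi)(x)=b_x\psi$ is bounded from $\Ran1_E$ to
$L^2(\R^2)\otimes\Ran1_{E-m/2}$. On $\Ran1_E$,
\begin{equation}\label{AJ}
(\omega+H)A-AH=J,\qquad\|\av x^jJ\|\le K,
\end{equation}
where $\omega$ acts on the variable $x$.
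\end{lemma}

\begin{proof}
Restrict $x$ to a bounded set, and let $n(E)<\infty$ be the squared norm
of $A1_E$. For a function $\Psi_x$ with values in $\Ran1_{E-m/2}$,
\eqref{comm} gives
\[
\Big\|\int b_x^*\Psi_x\,dx\Big\|^2
\le K\|\Psi\|^2+\iint\|b_y\Psi_x\|\,\|b_x\Psi_y\|\,dx\,dy
\le\big(K+n(E-m/2)\big)\|\Psi\|^2 .
\]
Thus $n(E)\le K+n(E-m/2)$, while $n(E)=0$ for $E<m/2$. The resulting
bound does not depend on the bounded set. Finally,
$(J\psi)(x)=([H,b_x]+b(\omega\vartheta_x))\psi$, and Lemma~\ref{aa}~iii)
proves \eqref{AJ}.
\end{proof}

We note that
\begin{equation}\label{pair}
\int\overline{h(x)}\,(A\psi)(x)\,dx=b(\vartheta h)\psi .
\end{equation}

\begin{theorem}[Existence of the wave operators]\label{exist}
For $h\in\cS_0$, the limits
$a_\pm^\#(h)=\lim_{t\to\pm\infty}\alpha_t(b^\#(h_t))$ exist in norm on
each $\Ran1_E$ and agree with \eqref{LSZ}. They leave $\cD$ invariant and
satisfy the canonical commutation relations. The operator $a_\pm(h)$
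lowers the energy by at least $m/2$ and annihilates all eigenvectors of
$H$. The operators $W_\pm$ are isometries, and they intertwine
$H|_{\cH_{\rm pp}}\otimes1+1\otimes{\rm d}\Gamma(\omega)$ with $H$.
\end{theorem}

\begin{proof}
By non-stationary phase, $|h_t|_j=O(t^{-2})$ for large $j$.
Lemma~\ref{aa}~iii) shows that $\alpha_t(a^\#(h_t))1_E$ has an integrable
derivative. By \eqref{ab} the limit is unchanged if $a^\#$ is replaced by
$b^\#$, which gives the statements on energy transfer. The time average
of $\alpha_s(a^*(h_s))$ differs from the expression in \eqref{LSZ} only
by the factor $\chi$. This is immaterial, because
$(1-\chi)\omega^{\pm1/2}h_s\to0$ in $\cS$, with all time derivatives.

The commutation relations follow from Lemma~\ref{aa}~ii), and
$\alpha_t(a^\#_\pm(h))=a_\pm^\#(e^{it\omega}h)$ by construction. Let
$\psi$ be an eigenvector, and choose $\vartheta$ with $\vartheta h=h$.
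Then $\|a_\pm(h)\psi\|=\lim\|b(h_t)\psi\|=0$ by \eqref{pair}, since
$h_t\to0$ weakly. The assertions on $W_\pm$ follow.
\end{proof}

\section{Local Compactness}\label{s:comp}

\begin{prop}\label{comp}
For each $E$ there are $\vartheta$ and $K$ with the following property.
For every large $R$ there is a compact operator $T_R\ge0$ on $\cH$ such
that
\begin{equation}\label{LC}
\|\psi\|^2\le\av{\psi,T_R\psi}+K\int_{|x|>R}\|b_x\psi\|^2dx,
\qquad\psi\in\Ran1_E .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the inequality on the lattice.}
Let $E'=E+1$, and choose $\vartheta=1$ on $\{\omega_\eps\le E'+2\}$ for
all small $\eps$. Let $O=\{|x|>2R\}$, and let $P$ belong to the radius
$2R$. The range of $\bar P$ is $\omega^{1/2}\ell^2(O)$, whence
\[
\bar P=\omega^{1/2}1_O(1_O\omega1_O)^{-1}1_O\omega^{1/2}
\le m^{-1}\omega^{1/2}1_O\omega^{1/2}.
\]
With $Y=\omega\phi+i\pi$, this gives
\begin{equation}\label{QY}
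1-Q_{2R}\le{\rm d}\Gamma(\bar P)\le\frac1{2m}\int_OY(x)^*Y(x)\,dx .
\end{equation}
We write $Y=(Y-Y^\chi)+(1-\vartheta)Y^\chi+\vartheta Y^\chi$.

For large $|x|$, the first term is $(\omega(1-\chi)\phi)(x)$. It has norm
$O(|x|^{-2})$ on $\Ran1_{E'}$, by \eqref{B3} and Corollary~\ref{fb}. For
the second term, note that $\omega\ge E'+2$ on the support of
$1-\vartheta$. Hence \eqref{eom} can be solved:
\[
(1-\vartheta)Y^\chi1_{E'}=\int_0^\infty e^{-sH}
\Big(e^{-s\omega}(1-\vartheta)[\omega^2,\chi]\phi\Big)e^{sH}1_{E'}\,ds .
\]
The symbol $e^{-s\omega}(1-\vartheta)$ has order zero, with seminorms
$O(e^{-s(E'+1)})$. So \eqref{B3} and Corollary~\ref{fb} show that this
term is $O(|x|^{-2})$ as well. The third term is $(2\omega)^{1/2}$
applied to $x\mapsto a_x$. Since the momentum support is bounded, this is
a convolution with a rapidly decreasing kernel.

Insert these facts and \eqref{ab} in \eqref{QY}. The errors are
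$O(R^{-1})\|\psi\|^2$, and for large $R$ we absorb them on the left:
\begin{equation}\label{LCl}
\|\psi\|^2\le2\av{\psi,Q_{2R}\psi}+K\int_{|x|>R}\|b_x\psi\|^2dx,
\qquad\psi\in\Ran1_{E'} .
\end{equation}

\emph{Step 2: no particles are lost in the limit.}
If $\psi$ is the lattice counterpart of a fixed vector \eqref{PE}, then
\begin{equation}\label{tight}
\|b_x\psi\|\le K_\psi\av x^{-2},
\end{equation}
uniformly in $\eps$ and $L$. To see this, use \eqref{SR} to move
$\alpha_t(a_x)$ to the time of $\alpha_s(\phi(F_i(s,\cdot)))$, and take
the equal-time commutator. As in the proof of \eqref{comm}, this bounds
$[b_x,\phi(F_i)]$, at bounded energy, by $\av x^{-2}$ times a Schwartz
seminorm of $F_i$. Now write $f(H)$ as an integral of time translations,
commute $b_x$ through the fields, and use that it annihilates the ground
state.

\emph{Step 3: the limit.}
By Theorem~\ref{trace}, the positive operators $2\cdot1_{E'}Q_{2R}1_{E'}$
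have trace at most $2e^{E'}K_{2R}$. Along a subsequence, their matrix
elements between polynomial vectors converge to those of an operator
$T_R\ge0$ on $\cH$. It has finite trace, by Fatou's lemma. By
\eqref{tight} and dominated convergence, \eqref{LCl} becomes \eqref{LC}
for $\psi\in\mathcal P_E$. Lemma~\ref{AA} extends it to the closure.
\end{proof}

\section{Propagation Estimates}\label{s:prop}

In this section $\psi\in\Ran1_E$ is an \emph{asymptotic vacuum}, that is,
$a_+(h)\psi=0$ for all $h\in\cS_0$. We take $\vartheta$ from
Proposition~\ref{comp}, and write $\psi_t=e^{-itH}\psi$ and
$F_R=1_{|x|>R}$.

\begin{prop}[Distant particles are at rest]\label{slow}
$\displaystyle\lim_{R\to\infty}\limsup_{t\to\infty}
\|F_R(\omega-m)A\psi_t\|=0$.
\end{prop}

\begin{proof}
By \eqref{pair}, $e^{it(\omega+H)}A\psi_t\to0$ weakly. Integrating
\eqref{AJ} forward and backward in time, we get
\begin{align}
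A\psi_t&=-i\int_0^\infty e^{is(\omega+H)}J\psi_{t+s}\,ds
\qquad\text{(weakly)},\label{fw}\\
A\psi_t&=e^{-it(\omega+H)}A\psi
+i\int_0^te^{-is(\omega+H)}J\psi_{t-s}\,ds .\label{bw}
\end{align}
Let $\mathbf e$ be a unit vector, and let the multiplier
$q\in C_0^\infty$ be supported in $\{\mathbf e\cdot k>0\}$. By
non-stationary phase, for large $j$,
\[
\|1_{\pm\mathbf e\cdot x>R}\;q\,e^{\pm is\omega}\av x^{-j}\|
\le K(R+s)^{-2}\qquad(s\ge0).
\]
Use \eqref{fw} on $\{\mathbf e\cdot x>R\}$ and \eqref{bw} on
$\{\mathbf e\cdot x<-R\}$. In the latter region the first term of
\eqref{bw} tends to zero, by the same bound and a density argument. Hence
$\limsup_t\|1_{|\mathbf e\cdot x|>R}\,qA\psi_t\|\le K/R$.

If $q$ is supported near a point $k\ne0$, this applies to two linearly
independent vectors $\mathbf e$. So $\limsup_t\|F_RqA\psi_t\|\le K/R$,
and a partition of unity extends this to all
$q\in C_0^\infty(\R^2\setminus0)$. On the support of $\vartheta$, the
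function $\omega-m$ is a uniform limit of such $q$.
\end{proof}

For $n\ge0$ we define vectors $\Phi^{n,R}_t=F_R^{\otimes n}A^n\psi_t$ in
$L^2(\R^{2n})\otimes\Ran1_E$. Explicitly,
\[
\Phi_t^{n,R}(x_1,\dots,x_n)=F_R(x_1)\cdots F_R(x_n)\;
b_{x_n}\cdots b_{x_1}\psi_t .
\]
They are bounded uniformly in $t$ and $R$. For a bounded vector-valued
function of $t$, let
\[
\|\Phi\|_{\rm av}^2=\limsup_{T\to\infty}\frac1T\int_0^T\|\Phi_t\|^2dt .
\]

\begin{prop}\label{rage}
If in addition $\psi\perp\cH_{\rm pp}$, then
$\lim_{R\to\infty}\|(1\otimes T)\Phi^{n,R}\|_{\rm av}=0$ for every $n$
and every compact operator $T$ on $\cH$.
\end{prop}

\begin{proof}
Write $\Phi=\Phi^{n,R}$, and let $\omega_l$ act on $x_l$. By \eqref{AJ},
\[
(i\partial_t-H-nm)\Phi_t
=\sum_{l=1}^nF_R^{\otimes n}(\omega_l-m)A^n\psi_t+O(R^{-1}).
\]
The term $l=1$ has norm at most $K\|F_R(\omega-m)A\psi_t\|$. In the other
terms, commute $b_{x_l}$ to the right. By \eqref{comm}, the commutators
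decrease rapidly in $x_l$, and they still do so after $\omega_l-m$ is
applied. They therefore contribute $O(R^{-1})$. By
Proposition~\ref{slow}, for every fixed $\tau>0$,
\begin{equation}\label{free}
\lim_{R\to\infty}\limsup_{t\to\infty}\sup_{0\le s\le\tau}
\|\Phi_{t+s}-e^{-is(H+nm)}\Phi_t\|=0 .
\end{equation}
It suffices to treat $T=|\xi\rangle\langle\xi|$, where $\xi$ is either an
eigenvector of $H$ or orthogonal to $\cH_{\rm pp}$.

Let $\xi\perp\cH_{\rm pp}$. The time average is unchanged if we replace
$t$ by $t+s$ and also average over $s\in[0,\tau]$. By \eqref{free},
\[
\limsup_{R\to\infty}\|\av{\xi,\Phi}_\cH\|_{\rm av}^2\le
K\Big\|\frac1\tau\int_0^\tau e^{isH}|\xi\rangle\langle\xi|e^{-isH}ds\Big\|.
\]
The right side tends to zero as $\tau\to\infty$, by Wiener's theorem.

Let $H\xi=\lambda\xi$. By \eqref{free} we may replace
$\av{\xi,\Phi_t}_\cH$ by
$\tau^{-1}\int_0^\tau e^{is(\lambda+nm)}\av{\xi,\Phi_{t+s}}_\cH\,ds$. By
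the definition of $\Phi$, the norm of this vector is at most
\[
K\Big\|\frac1\tau\int_0^\tau e^{is(\lambda+nm-H)}\psi\,ds\Big\| .
\]
This tends to zero as $\tau\to\infty$, because $\psi\perp\cH_{\rm pp}$.
\end{proof}

\section{Assembling the Proof: Asymptotic Completeness}\label{s:AC}

\begin{theorem}\label{vac}
Every asymptotic vacuum $\psi\in\cD$ orthogonal to $\cH_{\rm pp}$
vanishes.
\end{theorem}

\begin{proof}
Let $w_n=\lim_{R\to\infty}\|\Phi^{n,R}\|_{\rm av}^2$; the limit exists by
monotonicity. Apply \eqref{LC}, with a large radius $r\le R$, to the
vector $\Phi_t^{n,R}(x_1,\dots,x_n)$. Integrating over the $x_l$ and
averaging over $t$, we get
\[
\|\Phi^{n,R}\|_{\rm av}^2\le\|(1\otimes T_r^{1/2})\Phi^{n,R}\|_{\rm av}^2
+K\|\Phi^{n+1,r}\|_{\rm av}^2 .
\]
Let $R\to\infty$, using Proposition~\ref{rage}, and then $r\to\infty$.
This gives $w_n\le Kw_{n+1}$. But $A^n\psi_t=0$ if $nm/2>E$. Hence
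$\|\psi\|^2=w_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Sect.~\ref{s:limit} and Theorem~\ref{exist}, it remains to show that
$W_\pm$ are onto. The subspace $\mathcal M=(\Ran W_+)^\perp$ reduces $H$
and is orthogonal to $\cH_{\rm pp}$. Each $a_+(h)$ maps
$\mathcal M\cap\cD$ into $\mathcal M$, because $a_+^*(h)$ preserves the
span of the scattering states.

Suppose that $\mathcal M\ne0$. Choose $0\ne\psi\in\mathcal M$ with energy
at most $\inf\sigma(H|_{\mathcal M})+m/4$. Since $a_+(h)$ lowers the
energy by at least $m/2$, we have $a_+(h)\psi=0$ for all $h\in\cS_0$.
This contradicts Theorem~\ref{vac}. The proof for $W_-$ is the same, with
the direction of time reversed.
\end{proof}

\section{Outlook}\label{s:out}

Once Lemma~\ref{aa} and Proposition~\ref{comp} are known, the proof uses
nothing else about the interaction. It thus applies to any local
perturbation of a massive scalar field with these two properties. The
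form of the $\phi^4$ interaction enters only through the correlation
inequalities.

The positive mass is needed in Lemma~\ref{AA} and in
Sect.~\ref{s:AC}. The space cutoff is needed because the field must be
free at large distances, and our method does not remove it. We also
obtain no information on whether $H$ has eigenvalues embedded in
$[m,\infty)$. Any such eigenvalues are included in $\cH_{\rm pp}$.

\appendix

\section{Proof of Lemma~\ref{skel}}\label{a:rw}

It suffices to consider a finite ferromagnet with single-site potentials
$p_v(\phi_v^2)$, whose quartic part is $g_v\phi_v^4/4$. We may assume
$g_v>0$, the general case following by continuity. For
$\tau=(\tau_v)\ge0$, replace $p_v(\phi_v^2)$ by $p_v(\phi_v^2+2\tau_v)$.
Up to a constant, this adds $g_v\tau_v\phi_v^2$ to the potential. We mark
the resulting quantities by a subscript $\tau$, and let $Z(\tau)$ be the
ratio of the new partition function to the old one.

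The random walk representation \cite{BFS1,BFS2} provides positive
measures $\nu_{xy}$, depending only on the pair couplings, such that
\begin{equation}\label{RW}
\av{\phi_xF}=\sum_y\int W_{xy}(d\tau)\,\av{\partial_yF+\eta_yF}_\tau,
\qquad W_{xy}=Z\nu_{xy},\qquad\tau_v\nu_{xy}=\nu_{xv}*\nu_{vy}.
\end{equation}
(For $\eta\ne0$, apply the formula without field to $Fe^{\phi(\eta)}$.)
Let $G(x,y)$ be the mass of $W_{xy}$, so that $G=S$ at $\eta=0$ and
$\mg=G\eta$. By Griffiths' inequality and GHS,
\begin{equation}\label{dl}
0\le\delta_y(\tau):=\mg_y-\av{\phi_y}_\tau
\le2\sum_vg_v\tau_vS(y,v)\mg_v .
\end{equation}
Since $\partial_{\eta_y}\log Z=-\delta_y\le0$, we have $G\le S$, and
likewise $G_\tau\le S_\tau\le S$. The last identity in \eqref{RW} now
gives
\begin{equation}\label{split}
\int W_{xy}\,\tau_v=\int W_{xv}\,G_\tau(v,y)\le S(x,v)S(v,y),\qquad
\sum_y\eta_y\int W_{xy}\,\tau_v\le S(x,v)\mg_v .
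\end{equation}

\emph{Part i).} Let $\eta=0$, and write $1,\dots,4$ for the four points.
By \eqref{RW}, $-u_4$ is the sum of $\int W_{12}\,(S-S_\tau)(3,4)$ and
the terms for the other two pairings. Moreover,
\begin{equation}\label{int}
(S-S_\tau)(3,4)=\int_0^1d\theta\sum_vg_v\tau_v
\big[2S_{\theta\tau}(3,v)S_{\theta\tau}(v,4)+u_{4,\theta\tau}(3,4,v,v)\big].
\end{equation}
With Lebowitz' inequality and \eqref{split} this yields the first order
bounds
\[
0\le(S-S_\tau)(x,y)\le2\sum_wg_w\tau_wS(x,w)S(w,y),\qquad
0\le-u_{4,\tau}\le6\sum_wg_w\prod_iS(i,w).
\]
Replace the bracket in \eqref{int} by $2S(3,v)S(v,4)$, and then
$\int W_{12}\tau_v=\int W_{1v}S_\tau(v,2)$ by $S(1,v)S(v,2)$. The three
pairings produce the main term of i). We estimate the errors of these
replacements by the first order bounds, by \eqref{split}, and by its
iterate
\[
\int W_{12}\,\tau_v\tau_w\le S(v,w)\big[S(1,v)S(w,2)+S(1,w)S(v,2)\big].
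\]
Each error contains $g_vg_wS(v,w)^2$, with two external points attached
to $v$ and two to $w$, as claimed.

\emph{Part ii).} Taking $F=\phi_x-\mg_x$ in \eqref{RW}, and using
\eqref{dl} and \eqref{split}, we find
\[
\av{\phi_x;\phi_x}=G(x,x)-\sum_y\eta_y\int W_{xy}\,\delta_x
\ge G(x,x)-2\bar u^2I_2(x).
\]
Along the fields $\theta\eta$, $0\le\theta\le1$, \eqref{dl} gives
$\partial_\theta\log Z\ge-2\bar u^2\sum_vg_v\tau_v$. By \eqref{split},
$G(x,x)\ge S(x,x)-2\bar u^2I_2(x)$. This proves the first inequality.

For the second we need the bound
\begin{equation}\label{sq}
\av{\phi_x^2;\phi_v^2}\le2\big(\av{\phi_x\phi_v}^2-\mg_x^2\mg_v^2\big)
\le2S(x,v)^2+4\mg_x\mg_vS(x,v).
\end{equation}
If $\phi'$ is an independent copy of $\phi$, then Lebowitz' inequality in
a nonnegative field \cite[Sect.~4.3]{GJ2} states that
$\av{(\phi_x+\phi_x')^2;(\phi_v-\phi_v')^2}\le0$. Adding the same
inequality with $x$ and $v$ exchanged gives the first bound in
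\eqref{sq}, and GHS gives the second.

Now take $F=(\phi_x-\mg_x)^2-\av{\phi_x;\phi_x}$ in \eqref{RW}:
\[
\av{\phi_x;\phi_x;\phi_x}=-2\int W_{xx}\,\delta_x
+\sum_y\eta_y\int W_{xy}
\big(\av{\phi_x^2}_\tau-\av{\phi_x^2}+2\mg_x\delta_x\big).
\]
By \eqref{dl} and \eqref{split}, the first term is at least
$-4\bar\mg I_3$. By \eqref{sq}, the bracket in the second is at least
$-\sum_vg_v\tau_v(2S(x,v)^2+4\bar u^2S(x,v))$. So the second term is at
least $-\bar\mg(2I_3+4\bar u^2I_2)$. \qed

\section{Free Lattice Kernels}

The heat kernel on $\eps\Z^2$ obeys the standard bounds
\[
|\nabla_\eps^lp_\tau(x)|\le K(\sqrt\tau+\eps)^{-2-l}
e^{-|x|/(\sqrt\tau+\eps)},\qquad l=0,1.
\]
The covariance $C_\kappa$ is the periodization of
$\int_0^\infty e^{-\kappa^2\tau}(4\pi\tau)^{-1/2}e^{-t^2/4\tau}
p_\tau(x)\,d\tau$. Let $1\le\kappa\le2/\eps$, and let all periods be at
least one. Integrating the heat kernel bounds, we find $\gamma>0$ such
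that
\begin{equation}\label{B1}
0\le C_\kappa(z)\le\frac{Ke^{-3\gamma\kappa|z|}}{|z|_\eps},\qquad
|C_\kappa(z+v)-C_\kappa(z)|\le\frac{K|v|e^{-3\gamma\kappa|z|}}{|z|_\eps^2}
\quad\text{if }|v|\le\tfrac14|z|_\eps .
\end{equation}
The same representation gives $|C_\kappa(z)-C^\eps(z)|\le K\kappa$ for
$|z|\le1/(2\kappa)$. Splitting the integral of the cubes at this radius,
we obtain
\begin{equation}\label{B2}
|C_\kappa(0)-c_\eps|\le K\kappa,\qquad
\Big|\int C_\kappa^3-d_\eps\Big|\le K(1+\log\kappa).
\end{equation}

A smooth function $F$ on the Brillouin torus is a \emph{symbol of order
$p$} if $|\partial^\alpha F|\le K_\alpha\omega_\eps^{p-|\alpha|}$ for all
$\alpha$, uniformly in $\eps$. The symbols of $\omega_\eps$ and
$\nabla_\eps$ have order one. Those of $(1-e^{-\omega_\eps})^{-1}$ and of
$e^{-t\omega_\eps}$, $0\le t\le1$, have order zero. For $j>p+2$, the
derivatives of $F$ of order $j$ are integrable, uniformly in $\eps$.
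Integration by parts and periodization therefore give, for every $j$,
\begin{equation}\label{B3}
|(F\delta_y)(x)|\le K_j|x-y|^{-j},\qquad x,y\in\LL,\quad|x-y|\ge1,
\end{equation}
where $K_j$ is bounded by a multiple of finitely many of the $K_\alpha$.

\end{document}
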